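\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\renewcommand{\theequation}{\thethm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trdeg}{trdeg}

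\begin{document}

\title{A nowhere density theorem for $p$-adic isogeny orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G18 (primary), 14L05, 14G45, 14K02 (secondary).}
\keywords{Hecke orbits, $p$-divisible groups, Hodge--Tate periods, Jacobians}

\begin{abstract}
We prove that the abelian varieties isogenous to some point of a given proper subvariety of the Siegel moduli space are $p$-adically nowhere dense in the locus of supersingular reduction. We also prove that their Hodge--Tate periods are nowhere dense in the whole Lagrangian Grassmannian. We then apply these results to abelian varieties and $p$-divisible groups that are not isogenous to those of Jacobians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Isogeny orbits}
Fix a prime $p$ and write $C=\mathbb{C}_p$. A countable union of subvarieties can look very different in the complex and $p$-adic topologies. For example, the locus where the Picard number jumps in a smooth proper family is often dense over the complex numbers. Maulik and Poonen proved that it is nowhere dense among the $\cO_C$-points of the base \cite{MP}.

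Isogenies give another basic example of such a union. Let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. Let $Z\subset \cA_{g,C}$ be a closed subvariety of dimension less than $N_g=g(g+1)/2$. The \emph{isogeny orbit} $I(Z)$ is the set of $x\in\cA_g(C)$ such that $A_x$ is isogenous to $A_z$ for some $z\in Z(C)$. It contains every Hecke translate of $Z$. Its complex analogue is dense even when $Z$ is a point. The theorem of Maulik and Poonen suggests the following question.

\begin{ques}\label{ques:main}
Is $I(Z)$ nowhere dense in the $p$-adic topology?
\end{ques}

Baire's theorem shows that $I(Z)$ has empty interior. However, it gives no information about the closure of $I(Z)$, nor about algebraic points. The main difficulty comes from isogenies of $p$-power degree. They can carry a fixed ball towards the boundary of a residue disc, at different speeds in different directions. Thus there is no evident bound on the degrees of the translates of $Z$ that meet the ball.

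In this paper, we answer Question \ref{ques:main} on the open set $\cS\subset\cA_g(C)$ of points with good supersingular reduction. There is no hypothesis on $p$, $g$, or $Z$, and the conclusion already holds for $p$-divisible groups.

\begin{thm}[Theorem \ref{thm:moduli}]\label{thm:introA}
The set of $x\in\cS$ such that $A_x[p^\infty]$ is isogenous over $\cO_C$ to $A_z[p^\infty]$ for some $z\in Z(C)\cap\cS$ is nowhere dense. In particular, $I(Z)\cap\cS$ is nowhere dense in $\cS$.
\end{thm}

We do not answer Question \ref{ques:main} outside $\cS$; see Remark \ref{rem:limit}.

\subsection{Hodge--Tate periods}
The corresponding question for $p$-divisible groups has a complete answer. By a theorem of Scholze and Weinstein, a principally polarized $p$-divisible group of dimension $g$ over $\cO_C$ is determined by its Hodge--Tate period, a point of the Lagrangian Grassmannian $\Fl_g(C)$. Every point occurs. Let $P(Z)\subset\Fl_g(C)$ be the set of periods of groups that are isogenous to $A_z[p^\infty]$ for some $z\in Z(C)$ of good reduction. This set is stable under $\GSp_{2g}(\Q_p)$.

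\begin{thm}[Theorem \ref{thm:periods}]\label{thm:introB}
The set $P(Z)$ is nowhere dense in $\Fl_g(C)$.
\end{thm}

Both theorems follow from a conservation law for sequences of abelian schemes (Theorem \ref{thm:main}). Along an ultrafilter, a sequence in $\cA_g(\cO_C)$ has a limit over a large valued field. We attach two integers to this limit: the transcendence degree $d$ of its special fiber, and the rational rank $r$ of its period. For a sequence in $Z$, Abhyankar's inequality gives $d+r\le\dim Z$. On the other hand, a set that is dense in a ball of $\Fl_g(C)$ contains a sequence with $r=N_g$. Isogenies of unbounded degree can lower $r$, even to zero. We prove that whatever is lost from $r$ is gained by $d$.

\subsection{Application to Jacobians}
For $g\ge4$, Chai--Oort \cite{CO} (conditionally) and Tsimerman \cite{Ts} proved that some abelian variety of dimension $g$ over $\overline{\Q}$ is isogenous to no Jacobian. Masser and Zannier showed that most have this property, in the sense of heights \cite{MZ}. Theorem \ref{thm:introA} shows that the property can be forced by a $p$-adically open condition, arbitrarily close to any point of supersingular reduction (Corollary \ref{cor:jac}).

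\subsection{Related results}
For $g=1$, the $p$-adic distribution of Hecke orbits is described in detail by Herrero, Menares, and Rivera-Letelier; see \cite{HMR}. Y.~Fu has studied the $p$-adic density of Hecke orbits by means of monodromy. To our knowledge, Theorems \ref{thm:introA} and \ref{thm:introB} are new for $g\ge2$.

Our proof relies on the classification results of Scholze--Weinstein \cite{SW} and Fargues--Fontaine \cite{FF}. That certain Hecke correspondences reduce to Frobenius is the basis of the theory of the canonical subgroup \cite{Ka73}. The idea of tilting the resulting tower is due to Scholze \cite{Sch15}, and Lemma \ref{lem:frob} is a version of his anticanonical tower for an isotropic subspace of any dimension. Xie \cite{Xie} and Qiu \cite{Qiu} have applied tilting to unlikely intersections. Finally, the equality $d+r=N_g$ reflects the complementary dimensions of central leaves and of Newton strata in $\Fl_g$, found by Caraiani--Scholze \cite{CS}.

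\subsection{Notation}
We normalize the valuation $v$ by $v(p)=1$, and write $\F=\overline{\F}_p$. A \emph{$C$-field} is a complete algebraically closed extension of $C$ with a real valuation. The letter $\varpi$ denotes an element of $C$ with $0<v(\varpi)\le1$. We fix a generator of $\Z_p(1)$ over $C$.

For an extension $F'/F$ of valued fields with residue extension $k'/k$, put
\[
\delta(F'/F)=\trdeg(k'/k)+\dim_\Q\big(v(F'^\times)/v(F^\times)\big)\otimes\Q .
\]
This number is additive in towers, and it is unchanged by completion and by algebraic closure. Abhyankar's inequality states that $\delta(F'/F)\le\trdeg(F'/F)$.

Fix $M\ge3$ prime to $p$. From now on, $\cA_g$ is the fine moduli scheme over $\Z_p$ with full level $M$ structure. Let $V=\Q_p^{2g}$, with symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$. For a symmetric $g\times g$ matrix $S$, we write
\[
\Pi_S=\Big\{\sum_j(\alpha_je_j+\beta_jf_j)\ :\ \alpha=S\beta\Big\}.
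\]
These Lagrangians form a dense open cell of $\Fl_g$.

\section{Periods of $p$-divisible groups}

In this section, we recall the classification of $p$-divisible groups over $C$-fields. We then give a criterion for a period to descend to a subfield (Proposition \ref{prop:descent}), and we determine the special fiber of a group with generic period (Proposition \ref{prop:ss}).

\subsection{Background}
Let $F$ be a $C$-field and let $G$ be a $p$-divisible group over $\cO_F$. Write $T(G)=\Hom(\Q_p/\Z_p,G)$ and $V(G)=T(G)[1/p]$. The \emph{period} $\Pi(G)$ is the kernel of the Hodge--Tate map $V(G)\otimes F\to\omega_{G^\vee}\otimes F$. It has dimension $\dim G$. If $G$ is principally polarized of dimension $g$, a \emph{framing} is an isomorphism $\Z_p^{2g}\cong T(G)$ that preserves the alternating forms up to a unit. A framing makes $\Pi(G)$ a point of $\Fl_g(F)$.

Let $X_F$ be the Fargues--Fontaine curve \cite{FF}. Our generator of $\Z_p(1)$ gives a section $t$ of $\cO(1)$, which vanishes at a point $\infty$ with residue field $F$. Every vector bundle on $X_F$ is a direct sum of stable bundles $\cO(\lambda)$ with $\lambda\in\Q$. We have $H^0(\cO)=\Q_p$ and $H^1(\cO)=0$. Given a finite-dimensional $\Q_p$-vector space $V'$ and a subspace $\Pi\subset V'\otimes F$, there is a unique bundle
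\[
V'\otimes\cO\subset\cE(V',\Pi)\subset V'\otimes\cO(\infty)
\]
such that $\Pi$ is the kernel of $V'\otimes F\to\cE(V',\Pi)|_\infty$.

\begin{thm}[{\cite[Thm.~B, Thm.~5.1.4, Prop.~5.1.6]{SW}}]\label{thm:SW}\
\begin{enumerate}
\item The functor $G\mapsto(T(G),\Pi(G))$ is an equivalence from $p$-divisible groups over $\cO_F$ to pairs consisting of a finite free $\Z_p$-module $T$ and a subspace of $T\otimes F$.
\item Every $p$-divisible group $H$ over $\cO_F/\varpi$ is isogenous to one defined over $\F$. There is a fully faithful functor $H\mapsto\cE(H)$ from such groups, up to isogeny, to vector bundles on $X_F$. The slopes of $\cE(H)$ are the Newton slopes of $H$.
\item For $G$ over $\cO_F$, the natural map $V(G)\otimes\cO\to\cE(G\bmod\varpi)$ identifies its target with $\cE(V(G),\Pi(G))$.
\end{enumerate}
\end{thm}

The reference takes $\varpi=p$. This makes no difference, because reduction along a nilpotent thickening is an equivalence of isogeny categories. These constructions commute with duality and with extension of $F$. In particular, a principal polarization gives a perfect pairing $\cE\otimes\cE\to\cO(1)$, whose restriction to $V(G)$ is $t$ times the Weil pairing.

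An extension $F\subset F'$ of $C$-fields gives a faithfully flat map $\rho:X_{F'}\to X_F$ with $\rho^*\cO(\lambda)=\cO(\lambda)$.

\begin{lem}\label{lem:rigid}
Let $\cE,\cF$ be bundles on $X_F$ whose pullbacks are semi-stable of the same slope. Then $\Hom(\cE,\cF)=\Hom(\rho^*\cE,\rho^*\cF)$.
\end{lem}
\begin{proof}
Both bundles are sums of copies of a single $\cO(\lambda)$. Hence $\cE^\vee\otimes\cF$ is trivial, and $H^0(\cO)=\Q_p$ on both curves.
\end{proof}

\subsection{A descent criterion}
Let $G$ be a principally polarized $p$-divisible group over $\cO_{F'}$ with period $\Pi$. Let $U\subset V(G)$ be an isotropic subspace such that $\Pi\cap U_{F'}=0$. We write $\Pi_U$ for the image of $\Pi\cap U^\perp_{F'}$ in $(U^\perp/U)_{F'}$.

\begin{prop}\label{prop:descent}
Let $F\subset F'$ be a $C$-field. Assume the following.
\begin{enumerate}
\item The reduction of $G$ modulo $\varpi$ descends to $\cO_F/\varpi$, together with its polarization and the homomorphisms $\Q_p/\Z_p\to G$ in $U\cap T(G)$.
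\item The subspace $\Pi_U$ is defined over $F$, and it is the period of a group with supersingular special fiber.
\end{enumerate}
Then $\Pi$ is defined over $F$.
\end{prop}
\begin{proof}
By (1), there is a bundle $\cE$ on $X_F$, with a perfect pairing to $\cO(1)$, such that $\rho^*\cE=\cE(V(G),\Pi)$. Say that a section of a pulled-back bundle \emph{descends} if it comes from $X_F$. It suffices to show that every element of $V(G)$ descends. Indeed, $\Pi$ is then obtained by extension of scalars from the kernel of $V(G)\otimes F\to\cE|_\infty$.

The elements of $U$ descend by (1). Since $\Pi\cap U_{F'}=0$, they span a subbundle $\cU=U\otimes\cO$ of $\cE$. We have $H^1(X_F,\cU)=0$ and $H^0(X_{F'},\rho^*\cU)=U$. Consequently,
\begin{equation}\label{eq:lift}
\text{a section of $\rho^*\cE$ descends if its image in $\rho^*(\cE/\cU)$ descends.}
\end{equation}

The bundle $\rho^*\cU^\perp$ is the saturation of $U^\perp\otimes\cO$ in $\rho^*\cE$. Therefore
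\[
\rho^*(\cU^\perp/\cU)\cong\cE(U^\perp/U,\Pi_U),
\]
compatibly with the sections given by $U^\perp/U$. By (2), the right side is semi-stable of slope $1/2$, and it comes from $X_F$ together with these sections. By Lemma \ref{lem:rigid}, the isomorphism also comes from $X_F$. Now \eqref{eq:lift} shows that the elements of $U^\perp$ descend.

Pairing with these elements gives a map on $X_F$,
\[
\iota:\cE/\cU\longrightarrow(U^\perp)^\vee\otimes\cO(1).
\]
It is generically an isomorphism, hence injective. For $u\in V(G)$, the section $\iota(u)$ is $u'\mapsto\langle u,u'\rangle t$, which descends. The image of the descended section in the cokernel of $\iota$ vanishes after pullback, so it vanishes. Thus the class of $u$ in $\rho^*(\cE/\cU)$ descends, and we apply \eqref{eq:lift} again.
\end{proof}

\subsection{Generic periods}

\begin{defn}
Let $\Pi\in\Fl_g(F)$, and let $C(\Pi)\subset F$ be its field of definition over $C$. The \emph{rank} of $\Pi$ is
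\[
r(\Pi)=\dim_\Q\big(v(C(\Pi)^\times)/\Q\big)\otimes\Q .
\]
We call $\Pi$ \emph{generic} if $r(\Pi)=N_g$.
\end{defn}

The rank is invariant under $\GSp_{2g}(\Q_p)$. In particular, $r(\Pi(G))$ does not depend on the framing.

\begin{lem}\label{lem:block}
A generic $\Pi$ lies on no proper closed subvariety of $\Fl_{g,C}$. In particular, $\Pi=\Pi_S$ for some $S$. The lower right $h\times h$ block of $S$ defines a generic point of $\Fl_h$.
\end{lem}
\begin{proof}
Both claims follow from Abhyankar's inequality. For the second, note that adjoining the other $N_g-N_h$ entries raises the rank by at most $N_g-N_h$.
\end{proof}

\begin{prop}\label{prop:ss}
Let $G$ be a principally polarized $p$-divisible group over $\cO_F$ with generic period, and let $G_0$ be its special fiber. Then $G_0$ is supersingular. Moreover, $G_0[\Fr^{2s}]=G_0[p^s]$ for all sufficiently divisible $s\ge1$.
\end{prop}
\begin{proof}
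Let $g=\dim G$. By Theorem \ref{thm:SW}(1), we may replace $F$ by the completed algebraic closure of $C(\Pi(G))$. Its residue field is $\F$, by Abhyankar's inequality. The second claim then follows from the first. Indeed, a supersingular isocrystal over $\F$ has a basis fixed by $p^{-1}\Fr^2$, and in this basis any lattice is defined over a finite unramified extension of $\Z_p$.

We first show that $G$ is constant modulo some $\varpi$, as a polarized group. By Theorem \ref{thm:SW}(2), there is a quasi-isogeny $\phi:G_0\otimes\cO_F/p\to G\otimes\cO_F/p$. We may assume that it reduces to the identity. Write $\phi^*\lambda=\lambda_0u$, where $\lambda,\lambda_0$ are the polarizations. Then $u$ is self-adjoint and reduces to $1$. By full faithfulness, the algebra $\End(G_0\otimes\cO_F/p)[1/p]$ is the direct sum of the semisimple algebra $\End(G_0)[1/p]$ and the nilpotent ideal of maps that strictly raise slopes. This ideal is the kernel of reduction, so $u-1$ is nilpotent. Thus $u^{-1/2}$ is defined as a polynomial in $u$, and replacing $\phi$ by $\phi u^{-1/2}$ gives $\phi^*\lambda=\lambda_0$. The condition that $\phi$ and $\phi^{-1}$ be homomorphisms is defined by a finitely generated ideal (cf.\ \cite[Prop.~2.9]{RZ}), and it holds on the special fiber. Hence $\phi$ is an isomorphism modulo some $\varpi$.

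Suppose that $G_0$ is not supersingular. Consider the central leaf of $(G_0,\lambda_0)$, that is, the locus in $\cA_{g,\F}$ where the polarized $p$-divisible group is geometrically isomorphic to $(G_0,\lambda_0)$. By \cite{Oo04,Oo09}, it is non-empty and has positive dimension. Choose a point $x_0$ of the leaf over an algebraically closed field $k'$, with $x_0\notin\cA_g(\F)$. Choose a $C$-field $F'\supset F$ and an embedding of $W(\F)$-algebras $W(k')\subset\cO_{F'}$.

The polarized $p$-divisible group of $x_0\otimes_{k'}\cO_{F'}/\varpi$ is isomorphic to the reduction of $G$. By the Serre--Tate theorem \cite[Thm.~1.2.1]{Ka81}, there is $x\in\cA_g(\cO_{F'})$ with special fiber $x_0$ and $p$-divisible group $G\otimes\cO_{F'}$. The period of $x$ is defined over the completed algebraic closure of $C(x)$. Therefore $\delta(C(x)/C)\ge1+N_g$, which contradicts Abhyankar's inequality.
\end{proof}

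\section{Limits of abelian schemes}

In this section, we define the limit of a sequence of abelian schemes and its invariants $d$ and $r$. We then bound $d$ from below for a sequence that climbs a Frobenius tower (Lemma \ref{lem:tower}).

\subsection{The limit field}
Fix a non-principal ultrafilter on $\mathbb{N}$. Limits in $i$, and the words ``for almost all $i$,'' refer to this ultrafilter. Put
\[
L=\{(a_i)\in C^{\mathbb{N}}:\lim v(a_i)>-\infty\}\big/\{(a_i):\lim v(a_i)=+\infty\}.
\]
This metric ultrapower is a $C$-field, with valuation $\lim v(a_i)$. Write $k$ for its residue field. Notice that a sequence with $v(a_i)>0$ and $\lim v(a_i)=0$ has non-zero image in $k$.

Let $\kappa$ be the ultrapower of $\F$. The sequences in $W(\F)$ form a subring $W(\kappa)\subset\cO_L$. Let $K\subset L$ be the completed algebraic closure of $W(\kappa)[1/p]$. It is a $C$-field with value group $\Q$ and residue field $\kappa$.

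Let $X$ be a scheme of finite type over $\Z_p$, and let $x=(x_i)$ be a sequence in $X(\cO_C)$. Almost all $x_i$ lie in a single affine open. Taking limits of coordinates gives a point $x_L\in X(\cO_L)$, whose reduction we denote by $x_k\in X(k)$. This is functorial in $X$. It applies to $\Fl_g(C)=\Fl_g(\cO_C)$. By compactness, a sequence in $X(\Z_p)$ has its limit in $X(\Z_p)$.

\subsection{Two invariants of a sequence}

\begin{lem}\label{lem:cont}
Let $x=(x_i)$ be a sequence of framed points of $\cA_g(\cO_C)$. Then $x_L$ has an induced framing, and its period $\Pi(x_L)$ is the limit of the periods $\Pi(x_i)$.
\end{lem}
\begin{proof}
For each $m$, the given bases of $A_{x_i}[p^m](\cO_C)$ have a limit. This limit is a basis, because the Weil pairing commutes with limits. We obtain a framing of $x_L$.

The Hodge--Tate map comes from an integral map $T_pA\to\omega_{A^\vee}$. Modulo $p^m$, it sends a point $P\in A[p^m]=\Hom(A^\vee[p^m],\mathbb{G}_m)$ to $P^*(dT/T)$. This construction is algebraic, so it commutes with limits. Hence $\lim\Pi(x_i)\subset\Pi(x_L)$, and both spaces have dimension $g$.
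\end{proof}

\begin{defn}
For a sequence $x=(x_i)$ in $\cA_g(\cO_C)$, put
\[
d(x)=\trdeg(\kappa(x_k)/\kappa),\qquad r(x)=r(\Pi(x_L)).
\]
\end{defn}

\begin{lem}\label{lem:upper}
If all $x_i$ lie in a closed subscheme $Z\subset\cA_{g,C}$, then $d(x)+r(x)\le\dim Z$.
\end{lem}
\begin{proof}
We have $x_L\in Z(L)$, so $\trdeg(K(x_L)/K)\le\dim Z$. The period of $x_L$ is defined over the completed algebraic closure of $K(x_L)$. Thus $d(x)+r(x)\le\delta(K(x_L)/K)$.
\end{proof}

\subsection{Frobenius towers}
Let $q$ be a power of $p$. For a $C$-field $F$, the ring of integers of the tilt $F^\flat$ is
\[
\cO_F^\flat=\varprojlim_{a\mapsto a^q}\cO_F/\varpi .
\]
We write $\theta_0,\theta_1,\dots$ for the projections. Tilting preserves value groups and residue fields. It matches the $C$-fields in $L$ with the complete algebraically closed fields between $C^\flat$ and $L^\flat$ \cite[\S3]{Sch12}. We embed $\kappa$ in $\cO_K^\flat$ by $a\mapsto(a^{q^{-j}})_j$.

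Let $\Fr_q$ denote the absolute $q$-Frobenius. Suppose that we have points $x_i^j\in\cA_g(\cO_C)$ such that, for almost all $i$,
\begin{equation}\label{eq:tower}
\Fr_q(x_i^{j+1})=x_i^j\quad\text{in }\cA_g(\cO_C/\varpi)\text{ for all }j\ge0.
\end{equation}
Choose an affine open $Y\subset\cA_g$ containing $x_i^0$ for almost all $i$. For these $i$ it contains every $x_i^j$. The limits $x_L^j$ then define a point $x^\flat\in Y(\cO_L^\flat)$ with $\theta_j(x^\flat)=x_L^j\bmod\varpi$.

\begin{lem}\label{lem:tower}
Let $m_i\to\infty$, and let $y=(x_i^{m_i})$. Then $d(y)\ge\trdeg(\kappa(x^\flat)/\kappa)$.
\end{lem}
\begin{proof}
Let $h=(h_1,\dots,h_b)$ be regular functions on $Y_{\F_p}$. Suppose that $P(h(y_k))=0$ for a non-zero polynomial $P$ over $\kappa$. It suffices to find a non-zero polynomial over $\kappa$ that vanishes at $h(x^\flat)$.

Represent $P$ by polynomials $P_i$ over $\F$ with the same monomials. There is a rational $\varepsilon>0$ such that $P_i(h(y_i))\in\cO_C/\varpi$ is divisible by $p^\varepsilon$ for almost all $i$. Fix $j$, and raise this element to the power $q^{m_i-j}$. Since $m_i\to\infty$, we obtain from \eqref{eq:tower} that
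\[
P_i^{(q^{m_i-j})}\big(h(x_i^j)\big)=0\quad\text{in }\cO_C/\varpi
\]
for almost all $i$. Here the superscript indicates a power of the coefficients. The polynomials $P_i^{(q^{m_i})}$ define a non-zero polynomial $Q$ over $\kappa$. The display says that $\theta_j(Q(h(x^\flat)))=0$. As $j$ is arbitrary, $Q(h(x^\flat))=0$.
\end{proof}

\section{The conservation theorem}

\subsection{Isogenies of sequences with generic period}
We can now state the result from which the theorems of the introduction will follow.

\begin{thm}\label{thm:main}
Let $z=(z_i)$ be a sequence in $\cA_g(\cO_C)$. Suppose that there are $\Q_p$-linear isomorphisms $V_pA_{z_i}\cong V$ that carry the periods to points $\Pi_i\in\Fl_g(C)$ with generic limit. Then $d(z)+r(z)=N_g$.
\end{thm}

The isomorphisms need not respect the lattices or the alternating forms.

\subsubsection{Reduction steps}
Call $n\in\Z^g$ \emph{dominant} if $n_1\ge\dots\ge n_g\ge0$. For a framed point $x\in\cA_g(\cO_C)$, the vectors $p^{-n_j}e_j$ and $p^{n_j}f_j$ form a symplectic basis of a self-dual lattice in $V_pA_x$. We write $x(n)$ for the corresponding framed point. Thus there is a $p$-power quasi-isogeny $A_{x(n)}\to A_x$ that preserves the polarizations and level structures, and that acts by
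\[
e_j\mapsto p^{-n_j}e_j,\qquad f_j\mapsto p^{n_j}f_j .
\]

\begin{prop}\label{prop:main}
Let $x=(x_i)$ be a sequence of framed points such that $\Pi(x_L)$ is generic. For any dominant vectors $n_i$, the sequence $y=(x_i(n_i))$ satisfies $d(y)+r(y)\ge N_g$.
\end{prop}

\begin{lem}
Proposition \ref{prop:main} implies Theorem \ref{thm:main}.
\end{lem}
\begin{proof}
The upper bound in the theorem is Lemma \ref{lem:upper}. For the lower bound, transport the Weil pairing and the Tate module of $z_i$ to a form $b_i$ and a lattice $\Lambda_i$ in $V$.

We claim that $b_i$ is a multiple of the standard form for almost all $i$. Otherwise, subtract a multiple of the standard form and rescale. This gives primitive integral alternating forms $b'_i$ that vanish on $\Pi_i$ and satisfy $b'_i(e_1,f_1)=0$. Their limit $b'$ is a non-zero form over $\Z_p$ that vanishes on $\lim\Pi_i$. By Lemma \ref{lem:block}, it vanishes on every Lagrangian, so it is a multiple of the standard form. This contradicts $b'(e_1,f_1)=0$.

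Thus $\Lambda_i$ is self-dual up to a scalar. Compose our isomorphisms with scalars and, if necessary, with one fixed similitude of multiplier $p$. We may then assume that $\Lambda_i$ is self-dual for almost all $i$. By the Cartan decomposition, there are $\gamma_i\in\Sp_{2g}(\Z_p)$ and dominant $n_i$ such that $\gamma_i\Lambda_i$ is spanned by the vectors $p^{-n_{i,j}}e_j$ and $p^{n_{i,j}}f_j$. The limit of the $\gamma_i$ lies in $\Sp_{2g}(\Z_p)$, so composing with $\gamma_i$ keeps the limit period generic. Now the lattice $\Z_p^{2g}$ defines a framed point $x_i$ with $z_i=x_i(n_i)$. By Lemma \ref{lem:cont}, $\Pi(x_L)$ is generic.
\end{proof}

\subsubsection{Strategy of proof}
Each coordinate of $n_i$ either tends to infinity or is constant for almost all $i$. The \emph{type} of $(n_i)$ is the number $a$ of coordinates that tend to infinity. We argue by induction on $a$. Lowering the first $a$ coordinates together joins $y$ to a sequence of smaller type, through a tower of isogenies. In \S\ref{subsec:frob}, we show that this is a Frobenius tower. Lemma \ref{lem:tower} then bounds the transcendence degree of its tilt by $d(y)$. Finally, Proposition \ref{prop:descent} recovers the period at the bottom of the tower from the tilt and the period at the top.

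\subsection{A congruence with Frobenius}\label{subsec:frob}
For the rest of the section, fix $x$ as in Proposition \ref{prop:main}. By Lemmas \ref{lem:block} and \ref{lem:cont}, we may write $\Pi(x_L)=\Pi_S$ and, for almost all $i$, $\Pi(x_i)=\Pi_{S_i}$, where $S=\lim S_i$.

\begin{lem}\label{lem:split}
Let $(n_i)$ have type $a$, with constant coordinates $n_{a+1},\dots,n_g$, and let $y=(x_i(n_i))$. Put
\[
S'=(p^{n_j+n_l}S_{jl})_{a<j,l\le g},
\]
and let $G'$ be the framed $p$-divisible group over $\cO_L$ with period $\Pi_{S'}$. Then $\Pi_{S'}$ is generic, $r(y)=N_{g-a}$, and
\[
A_{y_L}[p^\infty]\cong(\Q_p/\Z_p)^a\times G'\times\mu_{p^\infty}^a .
\]
The Tate modules of the outer factors are spanned by $e_1,\dots,e_a$ and by $f_1,\dots,f_a$, respectively.
\end{lem}
\begin{proof}
The period matrix of $x_i(n_i)$ is $D_iS_iD_i$, where $D_i$ is diagonal with entries $p^{n_{i,j}}$. Its limit has lower right block $S'$ and is zero elsewhere. By Lemma \ref{lem:cont},
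\[
\Pi(y_L)=\langle f_1,\dots,f_a\rangle_L\oplus\Pi_{S'} .
\]
Now apply Theorem \ref{thm:SW}(1) and Lemma \ref{lem:block}.
\end{proof}

Keep this notation, and assume that $a\ge1$. By Proposition \ref{prop:ss}, we may choose $s\ge1$ such that
\[
G'_k[\Fr^{2s}]=G'_k[p^s]\qquad\text{and}\qquad p^s\equiv1\pmod M .
\]
Put $q=p^{2s}$ and $\mathbf{1}_a=(1,\dots,1,0,\dots,0)$, with $a$ ones. Let $\nu_i$ be any dominant vectors whose last $g-a$ coordinates are $n_{a+1},\dots,n_g$. Set
\[
x_i^j=x_i(\nu_i+sj\mathbf{1}_a)\qquad(j\ge0).
\]
Let $\psi_i^j:A_{x_i^{j+1}}\to A_{x_i^j}$ be $p^s$ times the natural quasi-isogeny. In the framings, it acts by
\begin{equation}\label{eq:psi}
e_l\mapsto e_l,\qquad f_l\mapsto qf_l\qquad(l\le a),
\end{equation}
and by $p^s$ on the other basis vectors. In particular, it is an isogeny. It preserves the level structures and multiplies the polarization by $q$.

\begin{lem}\label{lem:frob}
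There exist $j_0$ and $\varpi$ with the following property. For almost all $i$, and for every $j\ge j_0$, the kernel of $\psi_i^j$ agrees modulo $\varpi$ with the kernel of the relative $q$-Frobenius.
\end{lem}
\begin{proof}
Suppose not. For $h\ge1$, let $I_h$ be the set of $i$ for which the two kernels differ modulo $p^{1/h}$ for some $j\ge h$. These sets decrease with $h$, and each belongs to the ultrafilter. For $i\in I_1$, take the largest $h\le i$ with $i\in I_h$, and choose a corresponding index $j_i\ge h$. Then $j_i\to\infty$. Moreover, for each fixed $\varpi$, the kernels at the index $j_i$ differ modulo $\varpi$ for almost all $i$.

Let $B$ be the limit of the abelian schemes $A_{x_i^{j_i+1}}$. Lemma \ref{lem:split} applies to this sequence, with the same group $G'$. The limit of the kernels of $\psi_i^{j_i}$ is a finite flat subgroup of $B$, so it is determined by its generic fiber. By \eqref{eq:psi}, it is $G'[p^s]\times\mu_q^a$. By the choice of $s$, its special fiber is $B_k[\Fr^{2s}]$.

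For each $i$, the two kernels modulo $p$ are cut out by ideals in the coordinate ring of the $q$-torsion. These ideals are direct summands, of equal rank, of a free $\cO_C/p$-module of rank $q^{2g}$. Consider the matrix of the projection from one ideal to the quotient by the other. We have just shown that its limit is zero over $k$. Hence there is a fixed $\varpi$ that divides all of its entries for almost all $i$. The kernels then agree modulo $\varpi$, which is a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on the type $a$ of $(n_i)$. If $a=0$, then $r(y)=N_g$ by Lemma \ref{lem:split}. Assume that $a\ge1$, and choose $S'$, $G'$, $s$, and $q$ as above. With the convention $n_{g+1}=0$, put
\[
m_i=\lfloor(n_{i,a}-n_{a+1})/s\rfloor,\qquad\nu_i=n_i-sm_i\mathbf{1}_a .
\]
Then $m_i\to\infty$, the vectors $\nu_i$ are dominant, and their $a$th coordinates are bounded. Apply Lemma \ref{lem:frob}. After replacing $\nu_i$ by $\nu_i+sj_0\mathbf{1}_a$ and $m_i$ by $m_i-j_0$, we may assume that $j_0=0$. We have $y_i=x_i^{m_i}$. The sequence $(\nu_i)$ has type less than $a$, so $x^0=(x_i^0)$ satisfies
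\begin{equation}\label{eq:ind}
d(x^0)+r(x^0)\ge N_g .
\end{equation}

\textbf{Step 1: a small field.}
The equality of kernels identifies $\psi_i^j$ modulo $\varpi$ with the relative $q$-Frobenius. This identification respects the polarizations and the level structures. Thus \eqref{eq:tower} holds, and we obtain $x^\flat\in\cA_g(\cO_L^\flat)$.

Let $K'\subset L$ be the completed algebraic closure of $K(S')$. Let $F$ be the $C$-field between $K'$ and $L$ whose tilt is the completed algebraic closure of $K'^\flat(x^\flat)$. Abhyankar's inequality and Lemma \ref{lem:tower} give
\[
\delta(F/K')=\delta(F^\flat/K'^\flat)\le\trdeg(\kappa(x^\flat)/\kappa)\le d(y).
\]
Also, $\delta(K'/K)\le N_{g-a}=r(y)$. Therefore
\begin{equation}\label{eq:small}
\delta(F/K)\le d(y)+r(y).
\end{equation}

\textbf{Step 2: the period of $x^0_L$ is defined over $F$.}
We apply Proposition \ref{prop:descent} to $G=A_{x^0_L}[p^\infty]$ and $U=\langle e_1,\dots,e_a\rangle$. The computation in Lemma \ref{lem:split} shows that $\Pi(G)$ is given by a symmetric matrix with lower right block $S'$. Hence $\Pi(G)\cap U_L=0$ and $\Pi(G)_U=\Pi_{S'}$. This subspace is defined over $F$, and $G'_k$ is supersingular by Proposition \ref{prop:ss}. This verifies hypothesis (2).

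By construction, $x^\flat\in\cA_g(\cO_F^\flat)$. Applying $\theta_0$, we see that $x^0_L\bmod\varpi$ is defined over $\cO_F/\varpi$. It remains to descend $e_1,\dots,e_a$. Fix $l\le a$ and $m\ge1$. Let $\mathcal{T}\to\cA_g$ be the $p^m$-torsion of the universal abelian scheme. The vector $e_l$ defines points $P^j\in\mathcal{T}(\cO_L)$ above $x^j_L$. By \eqref{eq:psi}, the limit of the isogenies $\psi_i^j$ sends $P^{j+1}$ to $P^j$. Hence $\Fr_q(P^{j+1})=P^j$ modulo $\varpi$, and these points define $P^\flat\in\mathcal{T}(\cO_L^\flat)$ above $x^\flat$. Since $\mathcal{T}$ is finite over $\cA_g$ and $F^\flat$ is algebraically closed, $P^\flat$ lies in $\mathcal{T}(\cO_F^\flat)$. Thus $P^0\bmod\varpi$ is defined over $\cO_F/\varpi$. These points are compatible as $m$ varies, because $\cO_F/\varpi\to\cO_L/\varpi$ is injective. This verifies hypothesis (1).

\textbf{Step 3: the count.}
The residue field of $F$ contains $\kappa(x^0_k)$, and $F$ contains $C(\Pi(x^0_L))$ by Step 2. Therefore
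\[
\delta(F/K)\ge d(x^0)+r(x^0).
\]
Together with \eqref{eq:ind} and \eqref{eq:small}, this completes the induction.
\end{proof}

\begin{rem}
For a sequence of type $a$, we obtain $d(y)=N_g-N_{g-a}$. This is the dimension of a central leaf of $p$-rank $a$ whose local-local part is supersingular. Thus $y_k$ is a generic point of such a leaf, even if every $y_i$ has supersingular reduction.
\end{rem}

\section{Applications to isogeny orbits}

In this section, we deduce the theorems of the introduction. We fix a closed subscheme $Z\subset\cA_{g,C}$ with $\dim Z<N_g$.

\subsection{The period domain}

\begin{thm}\label{thm:periods}
The set $P(Z)$ is nowhere dense in $\Fl_g(C)$.
\end{thm}
\begin{proof}
Otherwise, $P(Z)$ is dense in some ball $\{\Pi_S:v(S_{jl}-S^0_{jl})>c\}$. Choose real numbers $\gamma_{jl}>c$, for $j\le l$, that are linearly independent in $\mathbb{R}/\Q$. By density, there are points $\Pi_{S_i}\in P(Z)$ with
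\[
v\big((S_i)_{jl}-S^0_{jl}\big)\longrightarrow\gamma_{jl}.
\]
Their limit is generic. By the definition of $P(Z)$, there are points $z_i\in Z(C)\cap\cA_g(\cO_C)$ and isomorphisms $V_pA_{z_i}\cong V$ that carry the periods to $\Pi_{S_i}$. Theorem \ref{thm:main} gives $d(z)+r(z)=N_g$. This contradicts Lemma \ref{lem:upper}.
\end{proof}

\subsection{The supersingular locus}

\begin{thm}\label{thm:moduli}
Let $\Sigma$ be the set of $x\in\cS$ such that $A_x[p^\infty]$ is isogenous over $\cO_C$ to $A_z[p^\infty]$ for some $z\in Z(C)\cap\cS$. Then $\Sigma$ is nowhere dense in $\cS$.
\end{thm}
\begin{proof}
Suppose that $\Sigma$ is dense near a point $w\in\cS$, with reduction $\bar w\in\cA_g(\F)$. Choose \'etale coordinates $t_1,\dots,t_{N_g}$ over $W(\F)$ centered at $\bar w$. They identify the residue disc of $\bar w$ with the open unit polydisc. Choose large real numbers $\gamma_l$ that are linearly independent in $\mathbb{R}/\Q$. There are points $x_i\in\Sigma$ in this disc with
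\[
v\big(t_l(x_i)-t_l(w)\big)\longrightarrow\gamma_l .
\]
Give them arbitrary framings. As in the previous proof, Theorem \ref{thm:main} and Lemma \ref{lem:upper} yield a contradiction once we know that $\Pi(x_L)$ is generic.

Let $F\subset L$ be the completed algebraic closure of $C(\Pi(x_L))$. By Theorem \ref{thm:SW}(1), the polarized group $A_{x_L}[p^\infty]$ descends to a polarized group $G$ over $\cO_F$. For a suitable $\varpi$, the point $x_L\bmod\varpi$ is the constant point $\bar w$. This gives a polarized isomorphism
\[
A_{\bar w}[p^\infty]\otimes\cO_L/\varpi\cong G\otimes\cO_L/\varpi .
\]
Both groups are supersingular. By Theorem \ref{thm:SW}(2) and Lemma \ref{lem:rigid}, this isomorphism comes from a quasi-isogeny over $\cO_F/\varpi$. That quasi-isogeny is a polarized isomorphism, by faithful flatness. The Serre--Tate theorem now shows that $x_L\in\cA_g(\cO_F)$. Hence $v(F^\times)$ contains every $\gamma_l$, so $r(\Pi(x_L))=N_g$.
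\end{proof}

Good supersingular reduction is invariant under isogeny, so $I(Z)\cap\cS\subset\Sigma$. This proves Theorem \ref{thm:introA}.

\begin{rem}\label{rem:limit}
In the residue disc of a point that is not supersingular, the sequences chosen above never have generic limit period, by Proposition \ref{prop:ss}. The period does not see the directions along the central leaf. Our argument therefore does not answer Question \ref{ques:main} in those discs, nor at points of bad reduction.
\end{rem}

\subsection{Jacobians}

\begin{cor}\label{cor:jac}
Let $g\ge4$.
\begin{enumerate}
\item There is a dense open subset of $\Fl_g(C)$ whose $p$-divisible groups are not isogenous to that of any Jacobian with good reduction.
\item There is a dense open subset of $\cS$ in which no abelian variety is isogenous to a Jacobian. The points of this subset defined over $\overline{\Q}$ are dense in $\cS$.
\end{enumerate}
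The same statements hold for hyperelliptic Jacobians when $g\ge3$.
\end{cor}
\begin{proof}
The closure of the Jacobian locus has dimension $3g-3$, which is less than $N_g$ for $g\ge4$. The closure of the hyperelliptic locus has dimension $2g-1$, which is less than $N_g$ for $g\ge3$. Apply Theorems \ref{thm:periods} and \ref{thm:moduli} to these subvarieties. Finally, algebraic points are dense in $\cA_g(C)$.
\end{proof}

\end{document}
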